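\documentclass[11pt]{amsart}
\usepackage[top=2cm, bottom=2cm, left=2.7cm, right=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eqdef}{\overset{\text{def.}}{=}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\bp}{\mathbf p}
\newcommand{\dd}{\,{\rm d}}

\title[Faber--Krahn for three and four phases]{On the sharp Faber--Krahn inequality for three and four phases: the tetrahedron and the Mercedes star}
\author{Claude}
\date{Autonomous unpublished manuscript}

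\begin{document}
\raggedbottom

\begin{abstract}
We prove that the regular tetrahedral partition is the unique spectral minimal $4$-partition of the sphere, and that three equal sectors form the unique spectral minimal $3$-partition of the disk. This settles two conjectures of Helffer, Hoffmann-Ostenhof and Terracini. More generally, we determine the minimal $3$- and $4$-partitions of the unit sphere, of the unit ball and of Gauss space in $\R^n$ for all $n\ge3$. The inequalities come with a quadratic remainder and a computable constant.

The proof uses no regularity theory for minimizers. We view the Rayleigh inequality of each cell as a signed measure, and use a Borsuk--Ulam type theorem to find one face of a rotated cube on which two of these measures are negative.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be an open subset of a Riemannian manifold $M$, possibly weighted, and let
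\[
 \lambda_1(\Omega)\eqdef\inf\left\{\int_\Omega|\nabla u|^2:\ u\in H^1_0(\Omega),\ \int_\Omega u^2=1\right\}.
\]
In Euclidean space and on the sphere, the Faber--Krahn inequality says that balls minimize $\lambda_1$ at fixed volume. Its Euclidean form was made quantitative, with the optimal exponent $2$, by Brasco--De Philippis--Velichkov~\cite{BDV}, and Guerra--Machado--Ramos~\cite{GMR} have recently obtained this exponent with a computable constant.

The analogous problem for $k$ competing phases asks for the value of
\[
 \mathfrak L_k(M)\eqdef\inf\ \max_{1\le i\le k}\lambda_1(\Omega_i),
\]
the infimum being taken over all \emph{$k$-partitions}, that is, $k$-tuples of pairwise disjoint nonempty open subsets of $M$. On the sphere, this number governs the order of vanishing at a point where $k$ segregated phases meet. Two hemispheres are optimal for $k=2$; see Friedland--Hayman~\cite{FH}, and Allen--Kriventsov--Neumayer~\cite{AKN} for the corresponding stability theory. For $k\ge3$ the cells cannot all be balls, and the Faber--Krahn inequality is no longer sharp. Its quantitative versions improve the resulting bound, but they do not identify the optimum.

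The theory of minimal partitions was developed by Helffer--Hoffmann-Ostenhof--Terracini~\cite{HHT09}. Apart from nodal partitions of eigenfunctions, very few minimizers have been identified; we refer to the surveys~\cite{BNH,OV}. The main example is the partition of $\Sph^2$ into three equal lunes, proved to be minimal in~\cite{HHT10}; for spheres of higher dimension see~\cite{ST,OV}. The next two cases have remained open, to the best of our knowledge. It was conjectured in~\cite{HHT10} that the minimal $4$-partition of $\Sph^2$ is the radial projection of a regular tetrahedron. In the disk, the conjectured minimal $3$-partition is the \emph{Mercedes star}, made of three equal sectors~\cite{HHT09,HH10}. Helffer and Hoffmann-Ostenhof~\cite{HH10} proved this under the additional assumption that the center lies on the boundary of the partition.

In this article we prove both conjectures, in a quantitative form. Let $\lambda_{\rm T}$ be the first Dirichlet eigenvalue of the equilateral spherical triangle with angles $2\pi/3$. Numerically $\lambda_{\rm T}=5.1591\ldots$, see~\cite{DS}, although we shall not use this value. For a $4$-partition of $\Sph^2$ we define the asymmetry
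\[
 \mathcal A(\Omega_1,\dots,\Omega_4)\eqdef\min\sum_{i=1}^4|\Omega_i\mathbin\Delta V_i|,
\]
where $(V_1,\dots,V_4)$ ranges over the regular tetrahedral partitions.

\begin{theorem}\label{thm.tetra}
There is a computable constant $c>0$ such that every $4$-partition of $\Sph^2$ satisfies
\[
 \max_i\lambda_1(\Omega_i)\ge\lambda_{\rm T}+c\,\mathcal A(\Omega_1,\dots,\Omega_4)^2 .
\]
In particular $\mathfrak L_4(\Sph^2)=\lambda_{\rm T}$. The exponent $2$ is optimal.
\end{theorem}

\begin{theorem}\label{thm.disk}
Every $3$-partition of the unit disk satisfies $\max_i\lambda_1(\Omega_i)\ge j_{3/2,1}^2$. Equality holds for three sectors of angle $2\pi/3$ and, up to null sets, for no other partition.
\end{theorem}

Here $j_{\alpha,l}$ is the $l$-th positive zero of $J_\alpha$. The word \emph{computable} is used as in~\cite{GMR}: our constants are built in finitely many steps from the spectral gaps, eigenfunctions, and trace and Sobolev constants of a few fixed domains. None of them comes from a compactness argument.

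Both theorems stem from one statement, valid in all dimensions. Let $k\in\{3,4\}$ and $n\ge k-1$. Let $M$ be the unit sphere $\Sph^{n-1}$ (with $n\ge3$), the unit ball $B^n$, or $\R^n$ with the standard Gaussian measure. All integrals are taken with respect to the measure of $M$. For $\nu\ge0$ we set, in these three cases respectively,
\[
 \Lambda(\nu)\eqdef\nu(\nu+n-2),\qquad \Lambda(\nu)\eqdef j_{\nu+n/2-1,1}^2,\qquad \Lambda(\nu)\eqdef\nu .
\]
By a \emph{simplex} we mean a $k$-tuple $\bp=(p_1,\dots,p_k)$ of unit vectors in $\R^n$ with $p_i\cdot p_j=-1/(k-1)$ for $i\ne j$. The associated \emph{standard partition} consists of the intersections of $M$ with the cones
\[
 V_i\eqdef\{x\in\R^n:\ x\cdot p_i>x\cdot p_j\text{ for all }j\ne i\}.
\]
Its cells have first eigenvalue $\Lambda(\nu_k)$, where $\nu_3=3/2$ and $\nu_4>0$ solves $\nu_4(\nu_4+1)=\lambda_{\rm T}$. We write $v_i=v_i^{\bp}$ for their positive first eigenfunctions, normalized in $L^2$ and extended by zero.

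\begin{theorem}\label{thm.main}
Let $k$, $n$ and $M$ be as above. Every $k$-partition of $M$ satisfies
\[
 \max_i\lambda_1(\Omega_i)\ge\Lambda(\nu_k).
\]
Moreover, there is a computable constant $C(n)$ such that, if $u_i\ge0$ is an $L^2$-normalized first eigenfunction of $\Omega_i$, then
\begin{equation}\label{eq.main}
 \min_{\bp}\sum_{i=1}^k\norm{u_i-v_i^{\bp}}_{L^2(M)}^2\le C(n)\Bigl(\max_i\lambda_1(\Omega_i)-\Lambda(\nu_k)\Bigr).
\end{equation}
Up to null sets, the standard partitions are the only minimal $k$-partitions of $M$.
\end{theorem}

Theorem~\ref{thm.disk} is the case $k=3$, $M=B^2$. Theorem~\ref{thm.main} also has a consequence for singularities. Blow-ups of optimal partitions and of harmonic maps into trees are homogeneous, and harmonic on each phase~\cite{CL08,OV}. Among those with at least four phases, the lowest frequency belongs to the tetrahedral cone, which is also the four-phase cone in Taylor's classification for soap films~\cite{Tay}.

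\begin{corollary}\label{cor.frequency}
Let $n\ge3$, and let $U_1,\dots,U_4$ be nonzero, nonnegative, locally Lipschitz functions on $\R^n$, homogeneous of degree $\nu$. Suppose that $U_iU_j=0$ for $i\ne j$ and that $U_i$ is harmonic in $\{U_i>0\}$. Then $\nu\ge\nu_4$. If $\nu=\nu_4$, the sets $\{U_i>0\}$ are the cones $V_i$ of a simplex.
\end{corollary}

\begin{proof}
The restriction of $U_i$ to $\Sph^{n-1}$ is a positive Dirichlet eigenfunction of its positivity set, hence a first one, with eigenvalue $\nu(\nu+n-2)$. Theorem~\ref{thm.main} gives $\nu\ge\nu_4$. In the case of equality, \eqref{eq.main} shows that this restriction is a multiple of $v_i^{\bp}$.
\end{proof}

Let us describe the argument on $\Sph^2$. Joining the center of each cell of the tetrahedral partition to its three vertices produces a spherical cube. The second \emph{Neumann} eigenvalue of a face of this cube turns out to be exactly $\lambda_{\rm T}$. Now suppose that four disjoint sets have first eigenvalues below $\lambda_{\rm T}$, with eigenfunctions $u_i$. Then the four signed measures
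\[
 Q_i(A)=\int_A\bigl(|\nabla u_i|^2-\lambda_{\rm T}u_i^2\bigr)
\]
have negative total mass. We show that, for \emph{any} four absolutely continuous measures of negative mass, the cube can be rotated so that two of them are negative on the same face. This contradicts the min--max principle on that face.

For stability we use a stronger form of the topological statement: the common face can be chosen to be a face on which both measures are \emph{smallest}. If the deficit is small, this forces both measures to be almost zero on all six faces. Trace inequalities then carry the information from one face to the next.

Several ingredients have antecedents. Bisecting a domain and imposing Neumann conditions on the cut goes back to Payne--Weinberger~\cite{PW}. Decompositions into cells with Neumann sides also underlie the recent proofs of the polygonal Faber--Krahn inequality by Wang~\cite{Wang} and Li~\cite{Li}. Our reduction of the dimension is modeled on the ham sandwich argument for the symmetry of soap bubbles, see~\cite{Hut}. The complex in Lemma~\ref{lemma.rotation} is the deleted product from the proof of the topological Tverberg theorem~\cite{BSS}. Finally, a Borsuk--Ulam type theorem already appears in~\cite{HHT10}, where it serves to locate antipodal points on the boundary of a partition.

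Section 2 computes the Neumann spectrum of the faces and proves the inequality of Theorem~\ref{thm.main}. Section 3 establishes stability in an orthant, which covers the case $n=k-1$ and yields Theorem~\ref{thm.tetra}. Section 4 passes from the orthant to the whole space. Section 5 gives a further application and indicates where the method stops.

\section{Preliminaries and a topological proof of the partition inequality}

Throughout, $d=k-1$, $m=n-d$ and $\Lambda=\Lambda(\nu_k)$. For an open set $A\subset M$ we write $H(A)$ for $H^1(A)$, with the additional requirement of vanishing on $\partial B^n$ when $M=B^n$. We put
\[
 \norm f_A\eqdef\norm f_{L^2(A)},\qquad q_A(f)\eqdef\int_A\bigl(|\nabla f|^2-\Lambda f^2\bigr).
\]
The sets $A$ that we use are intersections of $M$ with convex polyhedral cones. On such sets the trace on the flat sides is bounded from $H(A)$ to $L^2$. In the Gaussian case this follows from the divergence theorem, applied first to $f^2x$, which bounds $\norm{|x|f}_A$, and then to $f^2$ times a constant vector.

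\begin{definition}\label{def.family}
Let $\delta\ge0$. A \emph{$\delta$-family on $A$} is a $k$-tuple of nonnegative functions $u_i\in H(A)$ with $u_iu_j=0$ for $i\ne j$, such that the signed measures
\[
 Q_i(E)\eqdef q_E(u_i)-\delta\norm{u_i}_E^2,\qquad E\subset A,
\]
satisfy $Q_i(A)<0$ for all $i$.
\end{definition}

The first eigenfunctions of a partition form a $\delta$-family on $M$ as soon as $\max_i\lambda_1(\Omega_i)<\Lambda+\delta$. Note that $\nabla u_i\cdot\nabla u_j=0$ almost everywhere for $i\neq j$.

\subsection{The faces and their spectrum}

Write $\R^n=\R^d\times\R^m$ and consider the orthant
\[
 N\eqdef M\cap\bigl(\R^d\times(0,\infty)^m\bigr).
\]
If $m=0$, then $N=M$. Fix a simplex $\bp$ in $\R^d$ and set $x_i\eqdef x\cdot p_i$. Up to a null set, $N$ is the disjoint union of the $\binom k2$ congruent \emph{faces}
\[
 K_{ij}\eqdef\{x\in N:\ \min\{x_i,x_j\}>x_l\text{ for all }l\ne i,j\}.
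\]
The common side of two adjacent faces is called a \emph{wall}. We describe these objects through their projections to $\R^d$.

If $k=3$, the faces are three sectors of angle $2\pi/3$. We call $p_1,p_2,p_3$ the \emph{corners}, and say that $p_i$ and $p_j$ are the two \emph{opposite} corners of $K_{ij}$. The walls are the rays through the corners.

If $k=4$, the faces are the cones over the six faces of the cube with vertices $\pm p_i$, and these eight vectors are the \emph{corners}. For instance, $K_{12}$ has the two pairs of \emph{opposite} corners $\{p_1,p_2\}$ and $\{-p_3,-p_4\}$. The walls are the cones over the edges of the cube.

In both cases each corner belongs to $k-1$ faces, any two of which share a wall through that corner. To a corner $z$ we attach the function $v_z$ given by $v_{p_i}=v_i^{\bp}$ and $v_{-p_i}=v_i^{-\bp}$.

\begin{lemma}\label{lemma.spectrum}
One has $\nu_k<2$. On each face $K$, the Dirichlet energy on $H(K)$ has a simple lowest eigenvalue, with a positive eigenfunction, and its second eigenvalue is $\Lambda$. The corresponding eigenspace $\mathcal E_K$ is spanned by the functions $v_z-v_{z^*}$, where $z,z^*$ are opposite corners of $K$. All elements of $\mathcal E_K$ are odd under an isometric involution $\iota$ of $K$.
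\end{lemma}

\begin{proof}
We first separate variables. Let $C\subset\R^n$ be a convex polyhedral cone, with a Dirichlet or a Neumann condition on each side. Write the eigenvalues of $C\cap\Sph^{n-1}$ as $\nu(\nu+n-2)$ with $\nu\ge0$, and call these numbers $\nu$ the \emph{degrees} of $C$. The eigenfunctions extend to harmonic functions $h$, homogeneous of degree $\nu$. Each of them gives an eigenfunction $R_\nu(|x|)h(x)$ on $M\cap C$, with $R_\nu>0$ and eigenvalue $\Lambda(\nu)$.

In the ball and in Gauss space, the remaining eigenvalues are $j^2_{\nu+n/2-1,l+1}$ and $\nu+2l$ respectively, with $l\ge1$. They are all at least $\Lambda(2)$. For the ball this uses $j_{\alpha+2,1}<j_{\alpha,2}$, which holds because the recurrence $J_\alpha+J_{\alpha+2}=2(\alpha+1)J_{\alpha+1}/x$ gives $J_{\alpha+2}(j_{\alpha,2})<0$. Thus the eigenvalues of $M\cap C$ below $\Lambda(2)$ correspond exactly to the degrees below $2$.

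Gaussian eigenvalues add under products, and the Gaussian Neumann spectrum of $(0,\infty)$ is $\{0,2,4,\dots\}$. Hence, for a cone $C'\subset\R^d$, the Neumann degrees below $2$ of $C'\times(0,\infty)^m$ are those of $C'$, with the same harmonic functions. It is therefore enough to consider the faces in $\Sph^{d-1}$.

For $k=3$ the Neumann degrees of the sector are $0,\frac32,3,\dots$, all simple, and $\iota$ is the reflection in the bisector.

For $k=4$ we split the Neumann problem on the spherical square $K_{12}$ according to parity across its diagonals $\{x_1=x_2\}$ and $\{x_3=x_4\}$. This gives four problems on the triangle
\[
 T=\{x\in\Sph^2:\ x_1>x_2>x_3>x_4\}.
\]
An (even, even) eigenfunction extends by reflections to a spherical harmonic invariant under all permutations of the $x_i$. There is none of degree $1$ or $2$, so its eigenvalue is $0$ or at least $12$. By simplicity, $v_1$ is invariant under permutations of $x_2,x_3,x_4$. Hence $v_1-v_2$ is an (odd, even) eigenfunction. It is positive in $T$, so $\lambda_{\rm T}$ is the lowest eigenvalue in this class, and is simple there. A quarter turn of the square gives the same statement for the (even, odd) class, with eigenfunction $v_{-p_3}-v_{-p_4}$. The (odd, odd) class carries one more Dirichlet condition, which $v_1$ does not satisfy, so its eigenvalues exceed $\lambda_{\rm T}$.

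The second Neumann eigenvalue of the square is thus $\min\{\lambda_{\rm T},12\}$. To estimate it, choose Cartesian coordinates in which $K_{12}=\{Z>\max\{|X|,|Y|\}\}$. Integrating the identity $\Delta_{\Sph^2}Z^2=2-6Z^2$ over the square, whose area is $2\pi/3$, gives $\int_{K_{12}}Z^2=\frac{2\pi}9+\frac4{3\sqrt3}$. The average of $X^2$ is therefore
\[
 \frac13-\frac1{\sqrt3\,\pi}>\frac17 .
\]
Since $X$ has mean zero and $|\nabla X|^2=1-X^2$, its Rayleigh quotient shows that $\min\{\lambda_{\rm T},12\}<6$. Hence the second eigenvalue is $\lambda_{\rm T}$, and $\nu_4<2$. For $\iota$ we take the half turn of the square.
\end{proof}

\subsection{Two lemmas on signed measures}

Given orthonormal vectors $e_1,\dots,e_l$, put
\[
 M_l\eqdef\{x\in M:\ x\cdot e_1>0,\dots,x\cdot e_l>0\}.
\]
Thus $M_0=M$, and $M_m$ is congruent to $N$.

\begin{lemma}\label{lemma.bisection}
Let $l<m$, and let $(u_i)$ be a $\delta$-family on $M_l$. There is a unit vector $e_{l+1}$, orthogonal to $e_1,\dots,e_l$, such that $(u_i)$ restricts to a $\delta$-family on $M_{l+1}$.
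\end{lemma}

\begin{proof}
The unit vectors $e$ orthogonal to $e_1,\dots,e_l$ form a sphere of dimension $n-l-1\ge k-1$. Put $M^\pm=M_l\cap\{\pm x\cdot e>0\}$. By the Borsuk--Ulam theorem, we can choose $e$ with $Q_i(M^+)=Q_i(M^-)$ for $i\le k-1$. Replacing $e$ by $-e$ if needed, we also have $Q_k(M^+)\le Q_k(M^-)$. Then $Q_i(M^+)\le Q_i(M_l)/2<0$ for every $i$.
\end{proof}

The second lemma relies on Dold's theorem~\cite{Dold}, see also~\cite[Theorem~6.2.6]{Mat}: \emph{if $G$ is a nontrivial finite group, there is no continuous equivariant map from an $r$-connected $G$-space to a finite cell complex of dimension at most $r$ with a free cellular $G$-action.} We let $SO(d)$ act on the first factor of $\R^d\times\R^m$.

\begin{lemma}\label{lemma.rotation}
Let $Q_1,\dots,Q_k$ be absolutely continuous finite signed measures on $N$, and let $\mathcal F$ be the set of faces. There are $g\in SO(d)$, $K\in\mathcal F$ and $i\ne j$ such that
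\[
 Q_i(gK)=\min_{K'\in\mathcal F}Q_i(gK')\qquad\text{and}\qquad Q_j(gK)=\min_{K'\in\mathcal F}Q_j(gK').
\]
\end{lemma}

\begin{proof}
Suppose not. For $\eta>0$, let $y_i(g)$ be the probability vector on $\mathcal F$ proportional to
\[
 K\longmapsto\Bigl(\eta+\min_{K'}Q_i(gK')-Q_i(gK)\Bigr)_+ .
\]
It depends continuously on $g$. If $\eta$ is small, then $y_1(g),\dots,y_k(g)$ have pairwise disjoint supports for every $g$; otherwise a limit as $\eta\to0$ would give a common minimizing face. We obtain a continuous map $y$ from $SO(d)$ to the space $\mathcal X$ of $k$-tuples of probability vectors on $\mathcal F$ with pairwise disjoint supports.

The space $\mathcal X$ is a polyhedral complex. Its cells are products of simplices, indexed by disjoint nonempty sets $S_1,\dots,S_k\subset\mathcal F$, and have dimension
\[
 \sum_i(\#S_i-1)\le\binom k2-k .
\]
So $\dim\mathcal X=0$ if $k=3$, and $\dim\mathcal X=2$ if $k=4$.

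Let $\sigma\in SO(d)$ be the rotation of order $3$ that permutes $p_1,p_2,p_3$ cyclically. It permutes the faces, and $y_i(g\sigma)(K)=y_i(g)(\sigma K)$. Thus $y$ is $\mathbb Z_3$-equivariant. There are at most two orbits of $\sigma$ in $\mathcal F$, whereas a fixed point in $\mathcal X$ would require $k\ge3$ disjoint nonempty invariant sets. Hence the action on $\mathcal X$ is free.

For $k=3$ this contradicts Dold's theorem, because $SO(2)$ is connected. For $k=4$, compose $y$ with the double covering $\Sph^3\to SO(3)$. The rotation $\sigma$ lifts to a unit quaternion of order $3$, which acts on $\Sph^3$ by right multiplication, and the composition is equivariant. Since $\Sph^3$ is $2$-connected, Dold's theorem is contradicted again.
\end{proof}

\subsection{The qualitative inequality}

\begin{theorem}\label{thm.qualitative}
Every $k$-partition of $M$ satisfies $\max_i\lambda_1(\Omega_i)\ge\Lambda$.
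\end{theorem}

\begin{proof}
Otherwise there is a $0$-family on $M$. After $m$ applications of Lemma~\ref{lemma.bisection} and an orthogonal change of variables, we have a $0$-family on $N$. Since $Q_i(N)<0$, the minimum of $Q_i$ over the faces of any simplex in $\R^d$ is negative. Lemma~\ref{lemma.rotation} therefore gives a rotated face $K$ and $i\ne j$ with $q_K(u_i)<0$ and $q_K(u_j)<0$. As $u_iu_j=0$, the form $q_K$ is negative definite on a two-dimensional subspace of $H(K)$. This contradicts Lemma~\ref{lemma.spectrum}.
\end{proof}

\section{Sharp quantitative partition inequality in an orthant}

From now on $c$ and $C$ denote positive computable constants that depend only on $n$ and may change from line to line. The aim of this section is the following estimate.

\begin{proposition}\label{prop.orthant}
There is a computable $\delta_0>0$ with the following property. Let $(u_i)$ be a $\delta$-family on $N$ with $\delta\le\delta_0$, normalized by $\norm{u_i}_N=\norm{v_i}_N$. Then $Q_i(N)\ge-C\delta$ for all $i$. Moreover, there is a simplex $\bp$ in $\R^d$ such that, on each of its faces $K$ and for all $i$,
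\begin{equation}\label{eq.orthant}
 |u_i-v_i^{\bp}|\le\rho_K,\qquad\text{where }\norm{\rho_K}_{H^1(K)}\le C\sqrt\delta .
\end{equation}
\end{proposition}

We begin with what happens on a single face. In the next lemma we omit the subscript $K$.

\begin{lemma}\label{lemma.face}
There is a computable $\varepsilon_0>0$ such that the following holds for $0\le\varepsilon\le\varepsilon_0$. Let $f,g,h\in H(K)$ be nonnegative, with $fg=fh=gh=0$. Assume that $f\ne0$ and $q(f)\le\varepsilon\norm f^2$.
\begin{enumerate}
\item One has $q(g)\ge-4\varepsilon\norm g^2$.
\item If also $g\ne0$ and $q(g)\le\varepsilon\norm g^2$, there are $t>0$ and $\varphi\in\mathcal E_K$ such that
\[
 \norm{f-tg-\varphi}_{H^1}\le C\sqrt\varepsilon\,\norm\varphi,\qquad
 \tfrac12\norm\varphi\le\norm f\le\norm\varphi,\qquad \tfrac12\norm\varphi\le t\norm g\le\norm\varphi .
\]
\item Under the assumptions of \textup{(2)}, one has $q(h)\ge\varepsilon_0\norm h^2$.
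\end{enumerate}
\end{lemma}

\begin{proof}
For (2), choose $t>0$ so that $w=f-tg$ is orthogonal to the first eigenfunction of $K$. Write $w=\varphi+r$ with $\varphi\in\mathcal E_K$ and $r\perp\mathcal E_K$. The spectral gap above $\Lambda$ gives
\begin{equation}\label{eq.gap}
 c\norm r_{H^1}^2\le q(r)=q(w)=q(f)+t^2q(g)\le\varepsilon\norm w^2 .
\end{equation}
For small $\varepsilon_0$ it follows that $\norm r_{H^1}\le C\sqrt\varepsilon\norm\varphi$. Since $f=w_+$ and $tg=w_-$, we have
\begin{equation}\label{eq.parts}
 |f-\varphi_+|\le|r|,\qquad|tg-\varphi_-|\le|r| .
\end{equation}
Moreover $\varphi_-=\varphi_+\circ\iota$, so $\norm{\varphi_\pm}=\norm\varphi/\sqrt2$. This proves (2).

In (1) we may assume that $q(g)<0$. Then (2) applies, and \eqref{eq.gap} gives $t^2q(g)\ge-q(f)\ge-4\varepsilon t^2\norm g^2$.

For (3), reduce $\varepsilon_0$ so that \eqref{eq.parts}, used with $\varepsilon=\varepsilon_0$, implies
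\[
 \Bigl\|\frac g{\norm g}-\frac{f\circ\iota}{\norm f}\Bigr\|<\frac1{\sqrt2}.
\]
If $q(h)<\varepsilon_0\norm h^2$, the same inequality holds with $h$ in place of $g$. This is impossible, because $g$ and $h$ are orthogonal.
\end{proof}

We also need the behavior of $\mathcal E_K$ on the walls. By Lemma~\ref{lemma.spectrum}, after naming the corners of $K$ suitably, every nonzero $\varphi\in\mathcal E_K$ has the form
\begin{equation}\label{eq.leading}
 \varphi=a(v_z-v_{z^*})+b\,\psi,\qquad a\ge|b|,\qquad c\norm\varphi_K\le a\le C\norm\varphi_K .
\end{equation}
Here $\psi$ is the difference of the functions attached to the other two corners if $k=4$, and $b=0$ if $k=3$. We call $z$ a \emph{leading corner} of $\varphi$. Then $z^*$ is a leading corner of $-\varphi$.

Let $W$ be a wall through $z$. If $k=3$, then $v_z>0$ on $W$ and the other two functions vanish there; we set $\Sigma(W,z)=W$. If $k=4$, let $z'$ be the other corner of $W$. The wall runs from the center of the cell $\{v_z>0\}$ to one of its vertices, and likewise for $z'$. Thus $v_z$ and $v_{z'}$ are positive in the relative interior of $W$, the other six functions vanish there, and $v_{z'}/v_z\to0$ at $z$. We set
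\[
 \Sigma(W,z)\eqdef W\cap\{v_z>2v_{z'}\}.
\]
This set has positive measure in $W$, and $v_z,v_{z'}$ are linearly independent on it. For both values of $k$, if $z$ is a leading corner of $\varphi\in\mathcal E_K$ and $W$ is a wall of $K$ through $z$, then
\begin{equation}\label{eq.wall}
 \varphi\ge\tfrac12a\,v_z>0\qquad\text{on }\Sigma(W,z).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop.orthant}]
By Lemma~\ref{lemma.rotation}, after rotating the simplex and relabeling the functions, there is a face $K_0$ at which both $Q_1$ and $Q_2$ attain their minimum over the faces.

We say that the index $i$ is \emph{tight} on the face $K$ if $u_i\ne0$ on $K$ and
\begin{equation}\label{eq.tight}
 Q_i(K')\le C\delta\norm{u_i}_K^2\qquad\text{for every face }K'.
\end{equation}
The constant in \eqref{eq.tight} will be increased a bounded number of times, and $\delta_0$ is chosen at the end, small in terms of its final value. Taking $K'=K$, we see that Lemma~\ref{lemma.face} applies to tight indices with $\varepsilon=C\delta$. We claim the following.
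\begin{itemize}
\item[(a)] If $i$ is tight on $K$, then $Q_j(K)\ge-C\delta\norm{u_j}_K^2$ for all $j\ne i$.
\item[(b)] At most two indices are tight on any face.
\item[(c)] Let $i\ne j$ be tight on $K$, let $\varphi$ be given by Lemma~\ref{lemma.face}(2) for $(u_i,u_j)$, and let $z$ be a leading corner of $\varphi$. Then $i$ is tight on every face containing $z$, and $j$ is tight on every face containing $z^*$.
\end{itemize}
Items (a) and (b) follow from parts (1) and (3) of the lemma. To prove (c), let $K'\neq K$ contain $z$, and let $W$ be the common wall. By \eqref{eq.parts}, \eqref{eq.wall} and the trace inequality on $K$, we have $\norm{u_i}_{L^2(W)}\ge c\norm{u_i}_K$. The trace inequality on $K'$ then gives
\[
 c\norm{u_i}_K^2\le\norm{u_i}^2_{H^1(K')}\le Q_i(K')+C\norm{u_i}_{K'}^2\le C\delta\norm{u_i}_K^2+C\norm{u_i}_{K'}^2 .
\]
Hence $\norm{u_i}_{K'}\ge c\norm{u_i}_K$, and $i$ is tight on $K'$. The argument for $j$ is the same, with $-\varphi$ in place of $\varphi$.

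\smallskip
\emph{Step 1: every index $i$ is tight on all faces containing some corner $z_i$.}
Both $Q_1(K_0)$ and $Q_2(K_0)$ are negative. By Lemma~\ref{lemma.face}(1), $Q_i(K_0)\ge-C\delta\norm{u_i}_{K_0}^2$ for $i=1,2$. By the choice of $K_0$, this lower bound holds for $Q_i(K)$ on every face $K$. Since $\sum_KQ_i(K)<0$, we obtain \eqref{eq.tight}, so that $1$ and $2$ are tight on $K_0$. Now (c) provides $z_1$ and $z_2$, which are opposite corners of $K_0$.

Suppose that $k=3$. Every face contains $z_1$ or $z_2$, so (a) gives $Q_3(K)\ge-C\delta$ for all $K$. Summing again, $Q_3(K)\le C\delta$ for all $K$. Thus $3$ is tight on a face where $\norm{u_3}_K$ is largest, and (c) provides $z_3$.

Suppose that $k=4$. Every face contains $z_1$ or $z_2$, except for the face $K_\infty$ opposite to $K_0$. By (a), $Q_3$ and $Q_4$ are at least $-C\delta$ on the five other faces. By Lemma~\ref{lemma.face}(1), at least one of them, say $Q_3$, is at least $-C\delta$ on $K_\infty$ as well. It follows as before that
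\begin{equation}\label{eq.Q3}
 Q_3(K)\le C\delta\qquad\text{for every face }K.
\end{equation}
We claim that $\theta\eqdef\norm{u_3}_{H^1(N\setminus\overline{K_\infty})}\ge c$. The face $K_\infty$ is contained in the right-angled wedge $L\subset N$ bounded by the hyperplanes through two of its opposite walls. Let $s,s'$ be the reflections in these hyperplanes. The function
\[
 \tilde u=u_3-u_3\circ s-u_3\circ s'+u_3\circ ss'
\]
vanishes on both of them. With these Dirichlet conditions, the lowest degree of the wedge is $2$, since the product of the distances to the two hyperplanes is positive and harmonic. Therefore
\[
 q_L(\tilde u)\ge(\Lambda(2)-\Lambda)\norm{\tilde u}_L^2 .
\]
The three reflected copies of $L$ are disjoint from $K_\infty$, so $\norm{\tilde u-u_3}_{H^1(L)}\le3\theta$. As $\norm{u_3}_{H^1(N)}\le C$, this gives
\[
 q_L(\tilde u)\le q_N(u_3)+C\theta\le C\delta+C\theta,\qquad\norm{\tilde u}_L^2\ge\norm{u_3}_N^2-C\theta .
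\]
Since $\nu_4<2$, the claim follows.

By the claim and \eqref{eq.Q3}, there is a face $K\ne K_\infty$ with $\norm{u_3}_K\ge c$. The index $3$ is tight on it, and so is $1$ or $2$. Thus (c) provides $z_3$. By (b), $z_3$ is not a corner of $K_0$, so it is a corner of $K_\infty$. Now (a) gives $Q_4(K_\infty)\ge-C\delta$. Hence \eqref{eq.Q3} holds for $Q_4$, and the same argument provides $z_4$.

\smallskip
\emph{Step 2: the corners $z_i$ form a simplex.}
Step 1 produces $k(k-1)$ tight pairs $(i,K)$, and there are $\binom k2$ faces. By (b), exactly two indices are tight on each face, and $i$ is tight only on the faces containing $z_i$. This remains true if the constant in \eqref{eq.tight} is increased.

Apply (c) to an arbitrary face $K$, with tight indices $i$ and $j$. A corner is determined by the faces containing it, so $z=z_i$ and $z^*=z_j$. Thus $z_i$ and $z_j$ are opposite corners of $K$, and $z_i\cdot z_j=-1/(k-1)$. A pair of opposite corners determines its face, so all $\binom k2$ pairs of indices occur. Hence $(z_1,\dots,z_k)$ is a simplex with the same faces as the original one. We rename it $\bp$, so that $i$ and $j$ are the tight indices on $K_{ij}$. By (a), $Q_i(K)\ge-C\delta$ for all $i$ and $K$, which proves that $Q_i(N)\ge-C\delta$.

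\smallskip
\emph{Step 3: identification of the functions.}
By symmetry it suffices to consider $u_1$. On a face $K$ not containing $p_1$, Lemma~\ref{lemma.face}(3) and \eqref{eq.tight} give
\begin{equation}\label{eq.far}
 c\norm{u_1}^2_{H^1(K)}\le Q_1(K)\le C\delta,
\end{equation}
while $v_1=0$. On $K_{1j}$, by \eqref{eq.parts} and Step 2,
\[
 |u_1-(\varphi_j)_+|\le|r_j|,\qquad\norm{r_j}_{H^1(K_{1j})}\le C\sqrt\delta,\qquad\varphi_j=a_j(v_1-v_j)+b_j\psi_j,
\]
with $a_j\ge|b_j|$. Let $W$ be the wall between $K_{1j}$ and $K_{1l}$. The two traces of $u_1$ on $W$ agree, so \eqref{eq.wall} yields
\begin{equation}\label{eq.matching}
 \norm{\varphi_j-\varphi_l}_{L^2(\Sigma(W,p_1))}\le C\sqrt\delta .
\end{equation}

For $k=3$ this says that $|a_2-a_3|\le C\sqrt\delta$. For $k=4$, put $\bar v_i=v_{-p_i}$ and fix the signs by
\[
 \psi_2=\bar v_3-\bar v_4,\qquad\psi_3=\bar v_4-\bar v_2,\qquad\psi_4=\bar v_2-\bar v_3 .
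\]
The wall between $K_{12}$ and $K_{13}$ has corners $p_1$ and $-p_4$. On it,
\[
 \varphi_2-\varphi_3=(a_2-a_3)v_1-(b_2+b_3)\bar v_4 .
\]
By linear independence, \eqref{eq.matching} gives $|a_2-a_3|+|b_2+b_3|\le C\sqrt\delta$. The other two walls give the same bound for the pairs $(3,4)$ and $(4,2)$. The three sums $b_j+b_l$ determine $b_2,b_3,b_4$, and so $|b_j|\le C\sqrt\delta$.

In both cases we obtain, on $K_{1j}$,
\[
 |u_1-a_2v_1|\le|r_j|+|\varphi_j-a_2(v_1-v_j)|,
\]
and the right-hand side has $H^1$ norm at most $C\sqrt\delta$. Together with \eqref{eq.far} and the normalization $\norm{u_1}_N=\norm{v_1}_N$, this gives $|a_2-1|\le C\sqrt\delta$. Estimate \eqref{eq.orthant} follows.
\end{proof}

On $\Sph^2$, the majorant in \eqref{eq.orthant} also controls the cells themselves.

\begin{proof}[Proof of Theorem~\ref{thm.tetra}]
Here $k=4$ and $N=M=\Sph^2$. The deficit $\max_i\lambda_1(\Omega_i)-\lambda_{\rm T}$ is nonnegative by Theorem~\ref{thm.qualitative}. As the asymmetry is bounded, we may assume that the deficit is less than $\delta_0$. Take any $\delta\le\delta_0$ larger than the deficit, and apply Proposition~\ref{prop.orthant} to the first eigenfunctions. Since $u_i=0$ almost everywhere outside $\Omega_i$, we have, up to null sets,
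\[
 K\cap V_i\setminus\Omega_i\subset\{v_i\le\rho_K\}.
\]

The sphere consists of $24$ copies of the triangle $T=\{x_1>x_2>x_3>x_4\}\subset K_{12}\cap V_1$, so it is enough to estimate $|T\cap\{v_1\le\rho\}|$ with $\rho=\rho_{K_{12}}$. A central projection followed by an affine map identifies $T$ with $\{0<t<s<1\}$. We arrange that the side contained in $\partial V_1$ is $\{t=0\}$, and that the vertex of $V_1$ on it is the origin. Then
\begin{equation}\label{eq.nondeg}
 v_1\ge c\,t\sqrt s\qquad\text{in }T.
\end{equation}
Indeed, let $\Phi$ map the triangle $V_1$ conformally onto the unit disk, with $\Phi(p_1)=0$. Since $v_1$ is positive and superharmonic, comparison with $-\log|\Phi|$ on $\{|\Phi|>1/2\}$ gives $v_1\ge c(1-|\Phi|)$. By Schwarz reflection, $\Phi$ is conformal across the open sides and behaves like a power $3/2$ at the vertices. This proves \eqref{eq.nondeg}.

For almost every $s$, the set of $t\in(0,s)$ where $v_1\le\rho$ therefore has length at most
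\[
 \frac C{\sqrt s}\sup_t\rho(s,t)\le\frac C{\sqrt s}\int_0^s\Bigl(\frac\rho s+|\partial_t\rho|\Bigr)\dd t .
\]
Now $s^{-3/2}\in L^{5/4}(T)$, $s^{-1/2}\in L^2(T)$, and $H^1(T)$ embeds in $L^5(T)$. Integrating in $s$, we find
\[
 |T\cap\{v_1\le\rho\}|\le C\norm\rho_{H^1(T)}\le C\sqrt\delta .
\]
Hence $|V_i\setminus\Omega_i|\le C\sqrt\delta$ for all $i$. By disjointness, $|\Omega_i\setminus V_i|\le\sum_{j\ne i}|V_j\setminus\Omega_j|$. Letting $\delta$ decrease to the deficit proves the inequality.

To see that the exponent is optimal, displace one edge of a tetrahedral partition normally by $\varepsilon\chi$. Here $\chi\neq0$ is smooth, supported in the interior of the edge, and orthogonal there to $|\nabla v_1|^2=|\nabla v_2|^2$. By Hadamard's formula both adjacent eigenvalues change by $O(\varepsilon^2)$. The other five edges do not move, so the asymmetry is comparable to $\varepsilon$.
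\end{proof}

\section{Removing the restriction to an orthant}

Lemma~\ref{lemma.bisection} discards half of the domain at each step. We now recover the discarded halves, in reverse order. The point is the lower bound $Q_i\ge-C\delta$ on the half that was kept, which shows that the other half is almost optimal too. Let $\Gamma_l$ be the part of $\partial M_l$ contained in the hyperplanes $e_1^\perp,\dots,e_l^\perp$.

\begin{lemma}\label{lemma.induction}
There is a computable $\delta_*>0$ with the following property. Let $0\le l\le m$, and let $(u_i)$ be a $\delta$-family on $M_l$ with $\delta\le\delta_*$ and $\norm{u_i}_{M_l}^2=2^{-l}$. Then there is a simplex $\bp$ orthogonal to $e_1,\dots,e_l$ such that, for all $i$,
\[
 \norm{u_i-v_i^{\bp}}_{M_l}+\norm{u_i-v_i^{\bp}}_{L^2(\Gamma_l)}\le C\sqrt\delta,\qquad Q_i(M_l)\ge-C\delta .
\]
\end{lemma}

\begin{proof}
We use downward induction on $l$, reducing $\delta_*$ at each step. For $l=m$ the statement follows from Proposition~\ref{prop.orthant} and the trace inequality on the faces.

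Let $l<m$, and let $e_{l+1}$ be given by Lemma~\ref{lemma.bisection}. Write $M^\pm=M_l\cap\{\pm x\cdot e_{l+1}>0\}$ and $S=M_l\cap e_{l+1}^\perp$. Multiply each $u_i$ by a constant so that $\norm{u_i}^2_{M^+}=2^{-l-1}$. The inductive hypothesis on $M^+$ gives a simplex $\bp$, and shows that
\[
 \norm{u_i}_{L^2(S)}\ge c,\qquad Q_i(M^-)<-Q_i(M^+)\le C\delta .
\]
By the trace inequality on $M^-$,
\[
 c\le\norm{u_i}^2_{H^1(M^-)}\le C\delta+C\norm{u_i}_{M^-}^2 .
\]
Thus $\norm{u_i}_{M^-}\ge c$, and $(u_i)$ is a $C\delta$-family on $M^-$. We apply the inductive hypothesis there to $u_i/t_i$, where $t_i=\norm{u_i}_{M^-}/\norm{u_i}_{M^+}$, and obtain a second simplex $\bp'$. Comparing the two traces on $S$ gives
\begin{equation}\label{eq.gluing}
 \norm{v_i^{\bp}-t_iv_i^{\bp'}}_{L^2(S)}\le C(1+t_i)\sqrt\delta .
\end{equation}

Both simplices lie in $E=\{e_1,\dots,e_{l+1}\}^\perp$, and $S$ is invariant under the orthogonal group of $E$. Hence $v_i^{\bp}$ and $v_i^{\bp'}$ have the same norm on $S$, and \eqref{eq.gluing} gives $|t_i-1|\le C\sqrt\delta$. Let $\pi_E$ be the orthogonal projection onto $E$. By symmetry,
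\[
 \int_Sv_i^{\bp}(x)\,\pi_Ex=\kappa\,p_i,
\]
with $\kappa$ independent of $\bp$ and $i$. Moreover $\kappa>0$, because $x\cdot p_i>0$ on $V_i$. So \eqref{eq.gluing} also gives $|p_i-p_i'|\le C\sqrt\delta$.

Consequently $\bp'$ is the image of $\bp$ under a rotation of $E$ at distance at most $C\sqrt\delta$ from the identity. The function $v_i^{\bp}$ is a radial function times a homogeneous harmonic function, and the latter is locally Lipschitz because $V_i$ is convex. It follows that $v_i^{\bp}-v_i^{\bp'}$ has norm at most $C\sqrt\delta$ in $L^2(M_l)$ and in $L^2(\Gamma_l)$. Adding the estimates on $M^+$ and $M^-$ proves both assertions for the rescaled functions. Restoring the original normalization multiplies them by $1+O(\sqrt\delta)$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
The first inequality is Theorem~\ref{thm.qualitative}. The left-hand side of \eqref{eq.main} is at most $2k$, so we may assume that the deficit $\max_i\lambda_1(\Omega_i)-\Lambda$ is less than $\delta_*$. Apply Lemma~\ref{lemma.induction} with $l=0$, and let $\delta$ decrease to the deficit. This gives \eqref{eq.main}.

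If the deficit is zero, then $u_i=v_i^{\bp}$ for some simplex, so $M\cap V_i\subset\Omega_i$ up to a null set. Since the cones $V_i$ cover almost all of $M$ and the sets $\Omega_i$ are disjoint, $\Omega_i=M\cap V_i$ up to a null set.
\end{proof}

\section{Final comments}

\subsection{Other spaces with a circle action}

The argument for $k=3$ only uses a circle of isometries, and in this form it applies to any number of cells. Consider the flat torus $\mathbb T_b=(\R/\mathbb Z)\times(\R/b\mathbb Z)$. We claim that, for every $k\ge2$,
\[
 \mathfrak L_k(\mathbb T_b)=k^2\pi^2\qquad\text{if }b\le2/k .
\]
The upper bound is given by $k$ strips of width $1/k$. For $b\le2/k$, the second Neumann eigenvalue of such a strip is also $k^2\pi^2$. If a partition did better, then for every translate of the system of strips each $Q_i$ would be negative on some strip, and no two on the same one. This matches cells and strips bijectively, and the matching is locally constant under translation. A translation by $1/k$ gives a contradiction. Helffer and Hoffmann-Ostenhof~\cite{HH14} obtained this range for even $k$, and the range $b<1/k$ for odd $k$; see also~\cite{BNL}.

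\subsection{Limits of the method}

We have only treated the maximum of the eigenvalues. The problem for their sum requires information on all cells at once, while Lemma~\ref{lemma.rotation} compares two of them.

For the standard partition into $k\ge5$ cells, the dimension count in Lemma~\ref{lemma.rotation} is still exact, since $\binom k2-k=\dim SO(k-1)-1$. However, Dold's theorem no longer applies, and we do not expect Lemma~\ref{lemma.spectrum} to remain true.

Finally, the honeycomb conjecture of Caffarelli--Lin~\cite{CL07} is not settled here. The faces associated with $k$ regular hexagons on a torus are $3k$ rhombi, so the complex $\mathcal X$ has dimension $2k$, whereas there are only two translation parameters. An argument of the present kind would need a flexible family of decompositions in place of a group of isometries.

\end{document}
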